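\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\wH}{\widetilde H}
\newcommand{\msc}{m_{\mathrm{sc}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Local law and Tracy--Widom limit for exponential random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the adjacency matrix of dense exponential random graph models on $N$ vertices. We treat all non-critical ferromagnetic parameters, including low temperature and phase coexistence, as well as parameters of either sign in the Dobrushin regime. We prove a local semicircle law up to the spectral edges and GOE statistics in the bulk. The second largest and the smallest eigenvalue have GOE Tracy--Widom fluctuations. Their centering differs from that of the Erd\H{o}s--R\'enyi graph of the same density by an explicit shift, which is determined by the triangles contained in the graphs that define the model. When it is nonzero, the shift exceeds the fluctuations by a factor of order $N^{1/6}$.
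\end{abstract}

\maketitle

\section{Introduction}

Exponential random graphs are Gibbs measures on graphs whose Hamiltonian is a linear combination of subgraph counts. They are among the standard statistical models of networks, because they allow edges to interact \cite{FS}. A positive triangle coefficient, for instance, makes two vertices more likely to be joined when they have many common neighbours.

To first order, these graphs are often indistinguishable from Erd\H{o}s--R\'enyi graphs. For ferromagnetic parameters, Bhamidi, Bresler and Sly \cite{BBS} proved asymptotic independence of finitely many edges at high temperature. Chatterjee and Diaconis \cite{CD} showed that at any temperature the graph is close in cut distance to a constant graphon. Later work gave concentration inequalities \cite{SS,GN}, metastable mixing at low temperature \cite{BNN}, and central limit theorems for subgraph counts \cite{FLSZ}. At high temperature the model can be coupled to an Erd\H{o}s--R\'enyi graph so that about $N^{3/2}$ edges differ \cite{RR,GN}. This implies the global semicircle law, but it is far too coarse to determine the law of an individual eigenvalue.

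For the Erd\H{o}s--R\'enyi graph itself, the second largest eigenvalue has Tracy--Widom fluctuations \cite{EKYY,LS}, a fact that underlies spectral tests for network structure \cite{BS}. It is natural to ask whether this survives when the edges interact. The universality theorems for dependent entries that we know do not answer the question. Those of \cite{EKS,AEKS} require correlations to decay outside small neighbourhoods of an entry, and they locate the edge from the first two moments. In an exponential random graph each edge interacts with all of the $2N-4$ adjacent pairs, and we will see that the spectral edge depends on third order correlations. The local law of \cite{FKK} concerns Curie--Weiss type ensembles. The recent results \cite{MM,CL} allow dependence within the columns of a data matrix but keep the columns independent. The loop equations of \cite{BH} give a general route to universality, but they have to be verified for the model at hand. We are not aware of an earlier local law, or a limit law for the nontrivial extreme eigenvalues, for exponential random graphs.

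In this paper, we answer the question for all non-critical ferromagnetic models. Suppose that the model is built from graphs with $e_k$ edges, $\Delta_k$ triangles and coefficients $\beta_k$. Let $p$ be the limiting edge density and $\sigma^2=p(1-p)$. We prove that the adjacency matrix $A$ satisfies
\begin{equation}\label{eq:intro}
\frac{N^{1/6}}{\sigma}\Big(\lambda_2(A)-2\sigma\sqrt N+p-6\sigma^4\sum_k\beta_k\Delta_kp^{e_k-3}\Big)\longrightarrow \mathrm{TW}_1
\end{equation}
in distribution, where $\mathrm{TW}_1$ is the GOE Tracy--Widom law. Thus the limit law is universal, while the centering detects the interaction. We also prove a local law, eigenvector delocalization, and bulk universality at fixed energy.

Our analysis takes its main idea from the work of Hwang, Lee and Schnelli \cite{HLS} on sparse sample covariance matrices and from its predecessor \cite{LS}. There, a term of the cumulant expansion that is too large to be an error is moved into the self-consistent polynomial. A recursive moment estimate for the corrected polynomial then yields the shifted edge. In those papers the term comes from the fourth cumulant of independent entries. We expand instead in the \emph{conditional} cumulants of one entry given all the others, and the correction comes from the first of them. The conditional mean of the normalized adjacency matrix turns out to contain a multiple of the square of that matrix. The method applies to any matrix whose conditional moments satisfy Assumption~\ref{as:cond} below. Assumptions on conditional moments were used for the global semicircle law in \cite{GNT}.

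We do not treat critical parameters, large negative coefficients, or sparse versions of the model.

The paper is organized as follows. Section~\ref{sec:main} contains the model, the results and an outline of the proofs. In Section~\ref{sec:cond} we compute the conditional moments of the entries. The local law is proved in Section~\ref{sec:local}, and the Tracy--Widom limit and bulk universality in Section~\ref{sec:TW}.

\begin{remark}[Notational remark]
Positive constants $c,C$ are independent of $N$, and $a\sim b$ means $cb\le a\le Cb$. The eigenvalues of a symmetric matrix are $\lambda_1\ge\lambda_2\ge\cdots$. We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, $\langle B\rangle=N^{-1}\Tr B$, $\ee=N^{-1/2}(1,\dots,1)^T$ and $\Pi=I-\ee\ee^T$.
\end{remark}

\section{The model and main results}\label{sec:main}

\subsection{Motivating examples}

\subsubsection{The edge--triangle model}
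Give a graph with $n_e$ edges and $n_t$ triangles the weight $\exp(2\beta_1n_e+6\beta_2n_t/N)$. For $\beta_2\ge0$ there is a curve of first order phase transitions that ends at a critical point \cite{CD,RY}. Our results cover the whole half-plane except that point. Both spectral edges of $A$ move to the right by $6\beta_2p^2(1-p)^2$.

\subsubsection{Spectral tests for networks}
Suppose one tests the Erd\H{o}s--R\'enyi hypothesis by comparing $\lambda_2(A)$ with Tracy--Widom quantiles, in the spirit of \cite{BS}. By \eqref{eq:intro}, the test rejects with probability tending to one under any non-critical ferromagnetic model in which a graph with positive coefficient contains a triangle. It does so although the graph has no communities. If all the defining graphs are triangle-free, as in the star models, the rejection probability tends to the nominal level.

\subsection{Definitions and notations}

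Fix a single edge $F_1$ and simple graphs $F_2,\dots,F_{k_0}$, each with at least two edges and no isolated vertex. Let $v_k,e_k,\Delta_k$ be the numbers of vertices, edges and triangles of $F_k$.

\begin{definition}[Exponential random graph]
For $\beta\in\mathbb R^{k_0}$, the adjacency matrix $A$ of a simple graph on $\{1,\dots,N\}$ is given probability proportional to $\exp\mathcal H(A)$, where
\[
\mathcal H(A)=\sum_k\beta_kN^{2-v_k}\operatorname{inj}(F_k,A)
\]
and $\operatorname{inj}(F,A)$ is the number of injective homomorphisms from $F$ to the graph.
\end{definition}

Set
\[
U(x)=\sum_k\beta_kx^{e_k},\qquad S(x)=-x\log x-(1-x)\log(1-x),\qquad \varphi(x)=\frac1{1+e^{-2U'(x)}}.
\]
Let $\mathcal P\subset(0,1)$ be the set of global maximizers of $2U+S$. Each $p\in\mathcal P$ satisfies $\varphi(p)=p$. The maximum at $p$ is non-degenerate if and only if $\varphi'(p)=2p(1-p)U''(p)<1$.

\begin{definition}[Stochastic domination]
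An event holds with high probability if, for every $D$, its complement has probability at most $N^{-D}$ for large $N$. We write $Z\prec Z'$, or $Z=O_\prec(Z')$, if $|Z|\le N^\epsilon Z'$ with high probability for every $\epsilon>0$. Such bounds are uniform in all indices and parameters.
\end{definition}

The semicircle density is $\rho_{\mathrm{sc}}$. Its Stieltjes transform $\msc$ is the solution of $1+z\msc+\msc^2=0$ with $\im\msc>0$ for $\im z>0$. We let $W$ be an $N\times N$ GOE matrix with off-diagonal variance $1/N$, independent of everything else.

\subsection{Main results}

\begin{assumption}\label{as:beta}
One of the following holds.
\begin{enumerate}
\item[(F)] $\beta_2,\dots,\beta_{k_0}\ge0$, and $\varphi'(p)<1$ for every $p\in\mathcal P$.
\item[(D)] $\sum_k|\beta_k|e_k(e_k-1)<2$.
\end{enumerate}
\end{assumption}

In case (F) the set $\mathcal P$ is finite. In case (D) the function $2U+S$ is strictly concave, so $\mathcal P$ is a single point, and $|\varphi'|<1$. Let $p$ be the element of $\mathcal P$ closest to the edge density $\hat p$ of the graph, with ties broken arbitrarily. It is deterministic unless several phases coexist. Define
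\begin{equation}\label{eq:def}
\sigma=\sqrt{p(1-p)},\quad H=\frac{A+pI}{\sigma\sqrt N},\quad \omega=6\sigma^3\sum_k\beta_k\Delta_kp^{e_k-3},\quad\omega_N=\frac{\omega}{\sqrt N},\quad L_\pm=\pm2+\omega_N .
\end{equation}

\subsubsection{Local law up to the edges}
Let $G(z)=(H-z)^{-1}$, $m=\langle G\rangle$ and $m_0(z)=\msc(z-\omega_N)$. For fixed $K_0\ge 3$ and $\tau>0$, let
\[
\mathcal D=\{z=E+\ii\eta:\ |E|\le K_0,\ N^{-1+\tau}\le\eta\le20\}.
\]

\begin{theorem}\label{thm:local}
Under Assumption~\ref{as:beta}, uniformly on $\mathcal D$,
\begin{equation}\label{eq:local}
|m-m_0|\prec\frac1{\sqrt N}+\frac1{N\eta},\qquad \max_{i,j}|G_{ij}-\delta_{ij}m_0|\prec\sqrt{\frac{\im m_0}{N\eta}}+\frac1{N\eta}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:norm}
Under Assumption~\ref{as:beta}, for every $\epsilon>0$, with high probability
\[
L_--N^{-2/3+\epsilon}\le\lambda_N(H)\le\lambda_2(H)\le L_++N^{-2/3+\epsilon}.
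\]
The unit eigenvectors $\mathbf u_2,\dots,\mathbf u_N$ of these eigenvalues satisfy $\|\mathbf u_j\|_\infty\prec N^{-1/2}$.
\end{theorem}

\subsubsection{Tracy--Widom limit and bulk universality}

\begin{theorem}\label{thm:TW}
Under Assumption~\ref{as:beta}, for every fixed $k$, each of the vectors
\[
\big(N^{2/3}(\lambda_{j+1}(H)-L_+)\big)_{j\le k},\qquad \big(N^{2/3}(L_--\lambda_{N+1-j}(H))\big)_{j\le k}
\]
has the same limit in distribution as $\big(N^{2/3}(\lambda_j(W)-2)\big)_{j\le k}$. In particular, \eqref{eq:intro} holds.
\end{theorem}

\begin{theorem}\label{thm:bulk}
Under Assumption~\ref{as:beta}, for every $E\in(-2,2)$, the point process with points $N\rho_{\mathrm{sc}}(E)(\lambda_j(H)-E)$ converges in distribution to the $\mathrm{Sine}_1$ process of intensity one.
\end{theorem}

We show in Lemma~\ref{lem:expand} that $\hat p-p\prec N^{-1}$, so $p$ may be replaced by $\hat p$ throughout \eqref{eq:intro}. The results also hold if $\mathcal H$ is defined with all homomorphisms, as in \cite{CD}. This only adds finitely many terms with coefficients $O(N^{-1})$, which are absorbed in the error terms of Section~\ref{sec:cond}.

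\subsection{Outline of proofs}

The spectral analysis uses only the following properties of $H$.

\begin{assumption}\label{as:cond}
We have $H=X+f\ee\ee^T$ with deterministic $f\sim\sqrt N$. The matrix $X$ is real symmetric with zero diagonal, and $|X_{ij}|\le KN^{-1/2}$ for a constant $K$. For $i\ne j$, let $M_{ij}$ and $(1+\zeta_{ij})/N$ be the mean and variance of $X_{ij}$ conditionally on all other entries above the diagonal, and let $M_{ii}=0$. There is a constant $\omega$ such that, with $\omega_N=\omega/\sqrt N$:
\begin{enumerate}
\item $\max_{i,j}|M_{ij}|\prec N^{-1}$ and $\|\Pi(M-\omega_N(X^2-I))\Pi\|_F\prec N^{-1/2}$;
\item $\max_{i\ne j}|\zeta_{ij}|\prec N^{-1/2}$ and $\sum_{i\ne j}\zeta_{ij}\prec N$;
\item $\|X-M\|\le K$ with high probability.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:general}
The conclusions of Theorems~\ref{thm:local}--\ref{thm:bulk} concerning $H$ hold under Assumption~\ref{as:cond}, with $L_\pm=\pm2+\omega_N$.
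\end{theorem}

For $p\in\mathcal P$, let $\Omega_p$ be the event that $p$ is the element closest to $\hat p$.

\begin{proposition}\label{prop:ergm}
Let Assumption~\ref{as:beta} hold, and fix $p\in\mathcal P$ and $D>0$. Along the values of $N$ for which $\P(\Omega_p)\ge N^{-D}$, the matrix $H$ of \eqref{eq:def} satisfies Assumption~\ref{as:cond} under $\P(\,\cdot\,|\Omega_p)$, with $\omega$ as in \eqref{eq:def}.
\end{proposition}

The phases not covered have total probability $O(N^{-D})$, and $D$ is arbitrary. Hence these two statements imply Theorems~\ref{thm:local}--\ref{thm:bulk}.

To prove Theorem~\ref{thm:general}, we start from $1+zm=\langle HG\rangle$ and apply the following formula to each entry, conditionally on the others; compare \cite{LP,HLS}.

\begin{lemma}[Cumulant expansion]\label{lem:cum}
Let $h$ be a real random variable with finite moments and cumulants $\kappa^{(r)}$. Let $\Phi$ be smooth with bounded derivatives. Then
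\[
\E[h\Phi(h)]=\sum_{r=0}^{L}\frac{\kappa^{(r+1)}}{r!}\E[\Phi^{(r)}(h)]+O_L\Big(\E\Big[|h|^{L+2}\sup_{|y|\le|h|}|\Phi^{(L+1)}(y)|\Big]\Big).
\]
\end{lemma}

\begin{proof}
The formula is exact for polynomials of degree at most $L$. Subtract the Taylor polynomial of $\Phi$ at zero. Then use $|\kappa^{(r)}|\le C_r\E|h|^r$ and the positive correlation of increasing functions of $|h|$.
\end{proof}

The term $r=1$ produces $-m^2$, as usual. The term $r=0$ produces $\langle MG\rangle\approx\omega_Nm^3$. At both edges $m^2\approx1$, so $m^3\approx m$, and we are led to the corrected polynomial
\begin{equation}\label{eq:P}
P(m)=1+(z-\omega_N)m+m^2 .
\end{equation}
We estimate $P(m)$ by a recursive moment estimate along the Dyson matrix flow
\begin{equation}\label{eq:flow}
H_t=aH+bW,\qquad a=e^{-t/2},\quad b=\sqrt{1-e^{-t}},\qquad 0\le t\le T:=N^{-3/10}.
\end{equation}
We then show that the local statistics do not change along this flow. As in \cite{HLY}, the statistics at the end of the flow are identified by known results on Dyson Brownian motion.

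We use the following three results. In the first, $\|B\|_\square=N^{-2}\max_{S,S'}|\sum_{i\in S,j\in S'}B_{ij}|$ is the cut norm.

\begin{proposition}[{\cite[Theorems 3.2 and 4.1]{CD}}]\label{prop:CD}
Let $\beta_2,\dots,\beta_{k_0}\ge0$. For each $\delta>0$, with probability at least $1-Ce^{-cN^2}$ there is $p\in\mathcal P$ with $\|(A_{ij}-p)_{i,j}\|_\square\le\delta$.
\end{proposition}

The Hamiltonian in \cite{CD} differs from ours by $O(N)$, which does not affect this statement. In the next two results, $V$ is a deterministic real symmetric $n\times n$ matrix, $m_V(z)=n^{-1}\Tr(V-z)^{-1}$, and $W_n$ is a GOE matrix of size $n$ with off-diagonal variance $1/n$.

\begin{proposition}[{\cite[Theorem 2.2]{LY}}]\label{prop:LY}
Let $\eta_*=n^{-\phi}$ with $0<\phi<2/3$, and let $n^c\eta_*\le s^2\le n^{-c}$. Suppose that $\|V\|\le C$ and $\lambda_1(V)\le L+\eta_*$. Suppose also that, for $0\le x\le1$ and $\eta_*\le\eta\le10$,
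\begin{equation}\label{eq:reg}
\im m_V(L-x+\ii\eta)\sim\sqrt{x+\eta},\qquad \im m_V(L+x+\ii\eta)\sim\frac{\eta}{\sqrt{x+\eta}}.
\end{equation}
Let $\xi>\lambda_1(V)$ solve $sm_V'(\xi)=1$, and put $E_+=\xi-sm_V(\xi)$ and $\gamma=(-s^3m_V''(\xi)/2)^{-1/3}$. Then $(\gamma n^{2/3}(\lambda_j(V+\sqrt sW_n)-E_+))_{j\le k}$ has the same limit in distribution as $(n^{2/3}(\lambda_j(W_n)-2))_{j\le k}$, uniformly in $V$.
\end{proposition}

\begin{proposition}[{\cite[Theorem 2.2]{LSY}}]\label{prop:LSY}
Suppose that $\|V\|\le n^C$ and that $\im m_V(x+\ii\eta)\sim1$ for $|x-E|\le c$ and $n^{-9/10}\le\eta\le10$. Let $s\sim n^{-3/5}$. Let $\rho_s$ be the density of the free convolution of the spectral measure of $V$ with the semicircle law of variance $s$. Then the correlation functions of the points $n\rho_s(E)(\lambda_j(V+\sqrt sW_n)-E)$ converge to those of $\mathrm{Sine}_1$ against smooth compactly supported functions, uniformly in $V$.
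\end{proposition}

\section{Conditional moments of the entries}\label{sec:cond}

In this section, we prove Proposition~\ref{prop:ergm}. Fix $p\in\mathcal P$. Probabilities refer to the unconditioned measure, and estimates involving $p$ are claimed on the event $\Omega_p$.

For a pair $g=\{i,j\}$, let $p_g=p_{ij}$ be the conditional probability of $A_g=1$ given all other pairs. Let $\nabla_g$ be the difference of the values of a function at $A_g=1$ and at $A_g=0$. Then
\begin{equation}\label{eq:field}
p_{ij}=\frac1{1+e^{-h_{ij}}},\qquad h_{ij}=\nabla_{ij}\mathcal H=\sum_k\beta_k\sum_{(x,y)}N^{2-v_k}\sum_{\iota}\prod_{g\in E(F_k)\setminus\{xy\}}A_{\iota(g)} .
\end{equation}
Here $(x,y)$ runs over the $2e_k$ oriented edges of $F_k$. The map $\iota$ runs over injections of the vertex set of $F_k$ with $\iota(x)=i$ and $\iota(y)=j$. We call $x,y$ the \emph{roots} and the other vertices \emph{free}.

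The first lemma is an instance of Chatterjee's method \cite{Ch,ChD}. It holds for every $\beta$.

\begin{lemma}\label{lem:conc}
Let $\mathcal S$ be a set of pairs, and let the real weights $(w_g)_{g\in\mathcal S}$ depend only on the pairs outside $\mathcal S$. Then $Z=\sum_{g\in\mathcal S}w_g(A_g-p_g)$ satisfies $\P(|Z|>u\|w\|_2)\le2e^{-cu^2}$ for all $u>0$.
\end{lemma}

\begin{proof}
Condition on the pairs outside $\mathcal S$. By \eqref{eq:field}, $|\nabla_gp_{g'}|\le J_{gg'}$, where $J_{gg}=0$, $J_{gg'}=C/N$ for pairs that share one vertex, and $J_{gg'}=C/N^2$ for disjoint pairs. The symmetric matrix $J$ has bounded row sums. Hence $|\nabla_gZ|\le c_g:=|w_g|+\sum_{g'}J_{gg'}|w_{g'}|$, and $\sum_g|w_g|c_g\le C\|w\|_2^2$.

Let $Z^0,Z^1$ be the values of $Z$ at $A_g=0,1$. For real $\theta$,
\[
\big|\E[(A_g-p_g)e^{\theta Z}]\big|=\big|\E[p_g(1-p_g)\nabla_ge^{\theta Z}]\big|\le|\theta|c_g\E[p_g(1-p_g)(e^{\theta Z^1}+e^{\theta Z^0})]\le|\theta|c_g\E e^{\theta Z}.
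\]
Summing over $g$ with the weights $w_g$ gives $|\frac{d}{d\theta}\log\E e^{\theta Z}|\le C|\theta|\|w\|_2^2$. Integrate and apply Markov's inequality.
\end{proof}

In the next proof, Step 1 is a short version of the cavity argument of \cite{BNN}. Step 2 is a static version of the monotonicity argument of \cite{BBS}.

\begin{lemma}\label{lem:pij}
We have $\max_{i\ne j}|p_{ij}-p|\prec N^{-1/2}$.
\end{lemma}

\begin{proof}
\emph{Step 1.} In case (F), we first show that $\max|p_{ij}-p|\le C\delta'$ with high probability for each fixed $\delta'>0$.

Fix $i\ne j$ and a small $\delta\le\delta'$, and condition on the graph $A'$ induced on the other $N-2$ vertices. By Proposition~\ref{prop:CD}, we may assume that $A'$ is within $2\delta$ of the constant $p$ in cut norm. We will use the counting lemma. Consider the normalized count of a fixed graph in $A'$, with each vertex confined to a prescribed set. Replacing the edge factors by $p$ one at a time changes this count by $O(\delta+N^{-1})$.

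Let $x_i$, $x_j$ and $y$ be the fractions of vertices of $A'$ adjacent to $i$, to $j$, and to both. Copies of $F_k$ that use both $i$ and $j$ contribute $O(1)$ to $\mathcal H$. Hence, up to a term that depends only on $A'$,
\[
\mathcal H(A)=N\big(U_1(x_i)+U_1(x_j)\big)+O(\delta N+1),\qquad U_1(x)=\sum_k\beta_k\sum_{v\in V(F_k)}x^{\deg v}p^{e_k-\deg v}.
\]
The weighted arithmetic--geometric mean inequality gives $x^dp^{e-d}\le\frac dex^e+(1-\frac de)p^e$. The degrees of $F_k$ sum to $2e_k$, and the term $k=1$ gives equality. Therefore
\[
U_1(x)-U_1(p)\le2U(x)-2U(p).
\]
If some $\beta_k$ with $k\ge2$ is positive, this is strict for $x\ne p$, since $F_k$ has a vertex with $0<\deg v<e_k$. Otherwise $2U+S$ is strictly concave. In both cases $p$ is the unique maximizer of $U_1+S$.

By Stirling's formula and Pinsker's inequality, the number of choices of the two neighbourhoods with given $(x_i,x_j,y)$ is at most
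\[
\exp\big(N[S(x_i)+S(x_j)-2(y-x_ix_j)^2]+O(\log N)\big).
\]
For a triple within $O(N^{-1})$ of $(p,p,p^2)$, this number is $\exp(2NS(p)+O(\log N))$. There are $O(N^3)$ triples. So, if $\delta$ is small enough in terms of $\delta'$, the triple lies within $\delta'$ of $(p,p,p^2)$ with conditional probability at least $1-e^{-cN}$. The counting lemma applied to \eqref{eq:field} now gives $h_{ij}=2U'(p)+O(\delta')$, as required.

\emph{Step 2.} Let $p^+$ and $p^-$ be the largest and smallest of the $p_g$. Consider one of the normalized counts $n=N^{2-v_k}\sum_\iota\prod_gA_{\iota(g)}$ in \eqref{eq:field}. Every edge in the product has a free endpoint. Choose one edge and fix the images of all vertices except such an endpoint. The remaining sum has the form $\sum_lw_lA_{i'l}$, with weights $w_l\in\{0,1\}$ that do not involve the entries being summed. By Lemma~\ref{lem:conc}, it lies between $p^-\sum w_l$ and $p^+\sum w_l$, up to $O_\prec(\sqrt N)$. Removing the edges one after another gives
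\begin{equation}\label{eq:sandwich}
(p^-)^{e_k-1}-O_\prec(N^{-1/2})\le n\le(p^+)^{e_k-1}+O_\prec(N^{-1/2}).
\end{equation}

In case (F) it follows that $p^+\le\varphi(p^+)+O_\prec(N^{-1/2})$ and $p^-\ge\varphi(p^-)-O_\prec(N^{-1/2})$. By Step 1, both $p^\pm$ lie in a neighbourhood of $p$ in which $x-\varphi(x)$ has derivative at least $c$. This proves the claim.

In case (D), let $R=\max_g|p_g-p|$. By \eqref{eq:sandwich}, $|n-p^{e_k-1}|\le(e_k-1)R+O_\prec(N^{-1/2})$. The logistic function is $\frac14$-Lipschitz, so
\[
R\le\tfrac12\sum_k|\beta_k|e_k(e_k-1)R+O_\prec(N^{-1/2}),
\]
and the claim follows.
\end{proof}

Let $Y_{ij}=A_{ij}-p$ for $i\ne j$, $Y_{ii}=0$, $d_i=\sum_lY_{il}$ and $\bar Y=N^{-2}\sum_id_i$. Let $S$ be a set of vertices with $i\notin S$, and suppose that the weights $w_l$ do not involve the entries $(A_{il})_{l\in S}$. Lemmas~\ref{lem:conc} and~\ref{lem:pij} give
\begin{equation}\label{eq:star}
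\sum_{l\in S}w_lY_{il}\prec\sqrt N\max_l|w_l|.
\end{equation}
In particular, $d_i\prec\sqrt N$, and $(Y^2)_{ij}\prec\sqrt N$ for $i\ne j$. The next lemma uses the Hoeffding decomposition of subgraph counts, which also appears in \cite{SS,FLSZ}.

\begin{lemma}\label{lem:expand}
We have $\bar Y\prec N^{-1}$ and $\sum_{i\ne j}(p_{ij}-p)\prec N$. Moreover, for a constant $c_1$ and $c_3=6\sum_k\beta_k\Delta_kp^{e_k-3}$,
\begin{equation}\label{eq:expand}
p_{ij}-p=\frac{\sigma^2}N\big(c_1(d_i+d_j)+c_3(Y^2)_{ij}\big)+O_\prec(N^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
Substitute $A_g=p+Y_g$ in \eqref{eq:field} and expand. Each term corresponds to a set $\Gamma$ of edges of $F_k$ other than $xy$. Suppose that $\Gamma$ touches $u$ free vertices. Summing over the untouched ones, the term becomes $\beta_kp^{e_k-1-|\Gamma|}Z_\Gamma+O(N^{-1})$, where
\[
Z_\Gamma=N^{-u}\sum_\iota\prod_{g\in\Gamma}Y_{\iota(g)}.
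\]
The empty sets contribute $2U'(p)$ in total. A single edge gives $d_i/N$, $d_j/N$ or $\bar Y$, up to $O(N^{-1})$. The only other set with $u=1$ is a path of length two between the roots, which gives $(Y^2)_{ij}/N$. Such a path occurs $6\Delta_k$ times, once for each oriented edge of each triangle.

We claim that $Z_\Gamma\prec N^{-1}$ in all remaining cases. Then $u\ge2$ and $\Gamma$ is not a single edge. So $\Gamma$ touches two free vertices $x',y'$ such that $x'$ has a $\Gamma$-neighbour other than $y'$. Fix the images of all vertices except $x',y'$, and let $i'$ be the image of that neighbour. It suffices to show that the sum over the distinct images $l,l'$ of $x',y'$ is $O_\prec(N)$.

This sum is four times the average, over all subsets $S$ of the unused vertices, of the sum restricted to $l\in S$ and $l'\notin S$. The restricted sum has the form $\sum_{l\in S}w_lY_{i'l}$, where $w_l$ does not involve the entries joining $i'$ to $S$. Each $w_l$ is a bounded factor times a sum over $l'$ of a nonempty product of entries at $l'$. Thus \eqref{eq:star} gives $w_l\prec\sqrt N$, and a second application bounds the restricted sum by $O_\prec(N)$. This bound is uniform in $S$, and the sum never exceeds $N^2$. Hence it holds for every moment, and it passes to the average by Jensen's inequality. The claim follows.

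We have shown that
\[
h_{ij}-2U'(p)=N^{-1}\big(c_1(d_i+d_j)+c_3(Y^2)_{ij}\big)+c_2\bar Y+O_\prec(N^{-1}).
\]
Here $2c_1+c_2$ is the total coefficient of all single edges, which is $\sum_k2\beta_ke_k(e_k-1)p^{e_k-2}=2U''(p)$. The right side is $O_\prec(N^{-1/2})$. Taylor expansion therefore gives $p_{ij}-p=\sigma^2(h_{ij}-2U'(p))+O_\prec(N^{-1})$.

Now sum over $i\ne j$. Since $\sum_{i\ne j}(Y^2)_{ij}=\sum_ld_l^2+O(N^2)\prec N^2$, we obtain
\[
N^{-2}\sum_{i\ne j}(p_{ij}-p)=\varphi'(p)\bar Y+O_\prec(N^{-1}).
\]
By Lemma~\ref{lem:conc}, the left side is also $\bar Y+O_\prec(N^{-1})$. As $\varphi'(p)<1$, we conclude that $\bar Y\prec N^{-1}$, and the other claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ergm}]
We have $H=X+f\ee\ee^T$ with $X=Y/(\sigma\sqrt N)$ and $f=p\sqrt N/\sigma$. Since $\P(\Omega_p)\ge N^{-D}$, the estimates above hold with high probability under $\P(\,\cdot\,|\Omega_p)$. When $\hat p$ is close to $p$, changing one edge does not leave $\Omega_p$. So, with high probability, conditioning on $\Omega_p$ does not alter any $p_{ij}$, and
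\[
M_{ij}=\frac{p_{ij}-p}{\sigma\sqrt N},\qquad\zeta_{ij}=\frac{(1-2p)(p_{ij}-p)-(p_{ij}-p)^2}{\sigma^2}.
\]
Condition (2) and the first part of (1) follow from Lemmas~\ref{lem:pij} and~\ref{lem:expand}.

Put $b_i=\sigma c_1N^{-3/2}d_i\prec N^{-1}$ and note that $\omega=\sigma^3c_3$. By \eqref{eq:expand},
\[
M_{ij}-\omega_N(X^2-I)_{ij}-b_i-b_j\prec N^{-3/2}\qquad(i\ne j).
\]
For $i=j$ the same expression is $O_\prec(N^{-1})$, because $Y_{il}^2=\sigma^2+(1-2p)Y_{il}$ for $l\ne i$ implies $(X^2)_{ii}=1+O_\prec(N^{-1/2})$. The matrix $(b_i+b_j)$ vanishes after multiplication by $\Pi$ on both sides. This proves (1).

For a unit vector $\mathbf v$, Lemma~\ref{lem:conc} gives $\P(|\sum_{i\ne j}v_iv_j(A_{ij}-p_{ij})|>u)\le2e^{-cu^2}$. A union bound over a $\frac14$-net of the sphere with at most $9^N$ points proves (3).
\end{proof}

\section{Proof of local laws}\label{sec:local}

From now on $H$ satisfies Assumption~\ref{as:cond}. Since $\|M\|\le\|M\|_F\prec1$, we have
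\begin{equation}\label{eq:norms}
\|M\|+\|X\|\prec1,\qquad\|\Pi M\Pi\|\prec N^{-1/2}.
\end{equation}
In this section $G$ and $m$ refer to the matrix $H_t=\wH+af\ee\ee^T$ of \eqref{eq:flow}, where $\wH=aX+bW$ and $\|\wH\|\prec1$. All bounds are uniform in $t\in[0,T]$ and $z\in\mathcal D$. By Lipschitz continuity and a union bound over a net, they can be made to hold for all $z\in\mathcal D$ simultaneously.

Let $\partial_{ij}$ denote differentiation in the $(i,j)$ entry of a symmetric matrix. For $i\ne j$ we have $\partial_{ij}G_{kl}=-G_{ki}G_{jl}-G_{kj}G_{il}$. Given all other entries of $X$ and $W$, the cumulants of $\wH_{ij}$ satisfy
\begin{equation}\label{eq:cums}
\kappa^{(1)}_{ij}=aM_{ij},\qquad\kappa^{(2)}_{ij}=\frac{1+a^2\zeta_{ij}}N,\qquad|\kappa^{(r)}_{ij}|\le C_rN^{-r/2}.
\end{equation}
They are random, but they are constants in the conditional expectation and are never differentiated. We will use the identities
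\begin{equation}\label{eq:ids}
\sum_k|G_{kj}|^2=\frac{\im G_{jj}}\eta,\qquad af\,G\ee=(I+zG-G\wH)\ee .
\end{equation}
The first implies $|\partial_\eta G_{ij}|\le\max_k\im G_{kk}/\eta$. Hence $\eta\max_{i,j}|G_{ij}|$ is nondecreasing in $\eta$.

We dispose of the remainder in Lemma~\ref{lem:cum} once and for all. It involves matrices that differ from $H_t$ by $O_\prec(N^{-1/2})$ in one entry and its transpose. We always have $\max|G_{ij}|\prec\Gamma_0$ for some $1\le\Gamma_0\le N^{1/10}$. By the resolvent identity, the modification then changes the entries of $G$ by $O_\prec(N^{-1/2}\Gamma_0^2)$. Each further order of the expansion thus gains a factor $N^{-1/2}\Gamma_0$. On events of negligible probability we use $\|G\|\le N$. So the remainder is smaller than any given power of $N$ when $L$ is large, and we omit it.

\subsection{Estimates on the Green function entries}

The first lemma follows the scheme of \cite{HKR}.

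\begin{lemma}\label{lem:Q}
Let $1\le\Gamma_0\le N^{1/10}$ and $cN^{-1/2}\le\Psi\le1$ be deterministic. Suppose that $\max|G_{ij}|\prec\Gamma_0$ and $\max_i\im G_{ii}\prec N\eta\Psi^2$. Then
\[
Q_{ij}:=\delta_{ij}+(z+m)G_{ij}\prec\Gamma_0^3\Psi .
\]
\end{lemma}

\begin{proof}
Write $Q=Q_{ij}$. By \eqref{eq:ids}, $N^{-1}\sum_k|G_{kj}|^2\prec\Psi^2$ and $(af\ee\ee^TG)_{ij}\prec\Psi$. Also $\wH_{ii}\prec N^{-1/2}$. Hence
\[
Q=\sum_{k\ne i}\wH_{ik}G_{kj}+mG_{ij}+O_\prec(\Gamma_0\Psi).
\]
Multiply by $Q^{D-1}\bar Q^D$, take expectations, and expand in each $\wH_{ik}$.

The term $r=0$ has coefficient $a\sum_kM_{ik}G_{kj}\prec\Psi$. In the term $r=1$ with the derivative on $G_{kj}$, the coefficient is
\[
-\sum_{k\ne i}\frac{1+a^2\zeta_{ik}}N(G_{kk}G_{ij}+G_{ki}G_{kj})=-mG_{ij}+O_\prec(\Gamma_0^2\Psi),
\]
which cancels $mG_{ij}$.

In any other term, suppose that $n$ of the factors $Q,\bar Q$ are differentiated. The coefficient of the remaining $2D-1-n$ factors is bounded by
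\[
CN^{-(r-1)/2}\frac1N\sum_{k\ne i}|\partial_{ik}^{r_0}G_{kj}|\prod_{l=1}^n|\partial_{ik}^{r_l}Q|,\qquad r_0+\dots+r_n=r,\quad r_1,\dots,r_n\ge1 .
\]
We have $\partial_{ik}^{r_0}G_{kj}\prec\Gamma_0^{r_0+1}$ and $\partial_{ik}^{r_l}Q\prec\Gamma_0^{r_l+2}$. Since $\partial_{ik}m=-2(G^2)_{ik}/N\prec\Psi^2$, we also have
\[
\partial_{ik}Q\prec\Gamma_0^2\big(|G_{kj}|+|G_{ki}|+\Psi^2\big).
\]
Call the undifferentiated $G_{kj}$ and the first derivatives of $Q$ \emph{small} factors. In the average over $k$, up to two small factors each contribute $\Psi$, by the Cauchy--Schwarz inequality. If $r=n$, there are at least two small factors. If $r=n+1$, there is at least one. If $r\ge n+2$, the prefactor $N^{-(r-1)/2}$ suffices. In each case the coefficient is $O_\prec((\Gamma_0^3\Psi)^{n+1})$. Therefore
\[
\E|Q|^{2D}\prec\sum_{n=0}^{2D-1}(\Gamma_0^3\Psi)^{n+1}\E|Q|^{2D-1-n}.
\]
As $D$ is arbitrary, Young's and Markov's inequalities finish the proof.
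\end{proof}

\begin{lemma}\label{lem:apriori}
We have $\max|G_{ij}|\prec1$ and $N^{-1}\sum_j|\lambda_j(H_t)-z|^{-1}\prec1$. Suppose moreover that $\im m\prec\Xi$ for a deterministic $\Xi$ with $c(\eta+(N\eta)^{-1})\le\Xi\le C$. Then, with $\Psi=\sqrt{\Xi/(N\eta)}$,
\begin{equation}\label{eq:entry}
\max_i\im G_{ii}\prec\Xi,\qquad\max_{i,j}|G_{ij}-\delta_{ij}m|\prec\Psi,\qquad1+zm+m^2\prec\Psi .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\tau<1$. Put $\delta=\tau/10$. The first bound is trivial for $\eta\ge1$. Suppose that it holds at $E+\ii\eta'$, and let $z=E+\ii\eta\in\mathcal D$ with $N^{-\delta}\eta'\le\eta\le\eta'\le 1$. By monotonicity, $\max|G_{ij}(z)|\prec N^\delta$. Lemma~\ref{lem:Q} with $\Psi^2=N^\delta/(N\eta)$ then gives $Q_{ij}\prec N^{-\tau/10}$. Averaging $Q_{ii}$ over $i$ shows that $1+(z+m)m=o(1)$ with high probability. Hence $|m|\sim|z+m|\sim1$, and so $\max|G_{ij}(z)|\prec1$. A bounded number of such steps covers $\mathcal D$.

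The same argument works with $K_0+1$ in place of $K_0$. Thus every interval of length $\eta$ in $[-K_0-1,K_0+1]$ contains $O_\prec(N\eta)$ eigenvalues. This proves the second bound.

Finally,
\[
G_{ij}-\delta_{ij}m=\frac{Q_{ij}-\delta_{ij}N^{-1}\sum_kQ_{kk}}{z+m}.
\]
Suppose that $\max\im G_{ii}\prec\Xi'$ with $\Xi\le\Xi'\le C$. Lemma~\ref{lem:Q} improves this bound to $\Xi+\sqrt{\Xi'/(N\eta)}\le C\sqrt{\Xi\Xi'}$. Iteration gives $\max\im G_{ii}\prec\Xi$, and a last application of the lemma gives \eqref{eq:entry}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

The next lemma is where the correction in \eqref{eq:P} enters.

\begin{lemma}[Recursive moment estimate]\label{lem:rec}
Let $\Xi$ and $\Psi$ be as in Lemma~\ref{lem:apriori}, with $\im m\prec\Xi$. Suppose that $P'(m)\prec\Gamma$ for a deterministic $\Gamma$ with $c\Psi^2\le\Gamma\le C$. Set
\[
\mathcal E=\Psi^2+\frac{\sqrt{\Gamma\Xi}}{N\eta}+\frac\Gamma{\sqrt N}+\sqrt{\frac tN}.
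\]
Then, for every integer $D\ge1$,
\begin{equation}\label{eq:rec}
\E|P(m)|^{2D}\prec\sum_{n=0}^{2D-1}\mathcal E^{n+1}\E|P(m)|^{2D-1-n}.
\end{equation}
Consequently $P(m)\prec\mathcal E$.
\end{lemma}

\begin{proof}
Note that $N^{-1/2}\le C\Psi$, so errors of size $N^{-1}$ or $N^{-1/2}\Psi$ are $O(\mathcal E)$. By \eqref{eq:ids},
\begin{equation}\label{eq:Ge}
\|G\|\le\|G\|_F\prec N\Psi,\qquad\|G\ee\|\prec\sqrt N\Psi,\qquad af\,\ee^TG\ee\prec1+\|G\ee\|\prec\sqrt N\Psi .
\end{equation}

\emph{Step 1: the conditional mean.} We claim that
\begin{equation}\label{eq:drift}
a\langle MG\rangle=\omega_Nm+O_\prec(\mathcal E).
\end{equation}
Let $B=M-\omega_N(X^2-I)$, so that $\|B\|\prec1$. Since $B-\Pi B\Pi=\ee\ee^TB+\Pi B\ee\ee^T$ and $G^T=G$,
\[
|\Tr BG|\le\|\Pi B\Pi\|_F\|G\|_F+2\|B\|\|G\ee\|\prec\sqrt N\Psi .
\]
Next, $\|a(X^2-I)-(\wH^2-I)\|\prec\sqrt t$. With the second bound of Lemma~\ref{lem:apriori}, this gives
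\[
a\langle MG\rangle=\omega_N\langle(\wH^2-I)G\rangle+O_\prec\big(\Psi^2+\sqrt{t/N}\big).
\]
Apply $\wH G=I+zG-af\ee\ee^TG$ twice, and use \eqref{eq:Ge} and $\Tr\wH=b\Tr W\prec1$. We find that
\[
\langle(\wH^2-I)G\rangle=(z^2-1)m+z+O_\prec(\Psi)=m^3+(z-m)(1+zm+m^2)+O_\prec(\Psi)=m^3+O_\prec(\Psi).
\]
Finally, $m^3-m=m(mP'(m)-P(m))\prec\Gamma+\Psi$. This proves \eqref{eq:drift}.

\emph{Step 2: the expansion.} By \eqref{eq:entry}, the diagonal of $\wH$ contributes $bm\langle W\rangle+O_\prec(N^{-1/2}\Psi)\prec\Psi^2$ to $\langle\wH G\rangle$. Using $1+zm=\langle H_tG\rangle$ and \eqref{eq:Ge}, we get
\[
P(m)=\frac1N\sum_{i\ne j}\wH_{ij}G_{ij}-\omega_Nm+m^2+O_\prec(\Psi^2).
\]
Multiply by $P^{D-1}\bar P^D$, take expectations, and expand in each $\wH_{ij}$. By \eqref{eq:drift}, the term $r=0$ cancels $-\omega_Nm$ up to $O_\prec(\mathcal E)$.

In the term $r=1$ with the derivative on $G_{ij}$, the coefficient is
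\[
-\frac1{N^2}\sum_{i\ne j}(1+a^2\zeta_{ij})(G_{ii}G_{jj}+G_{ij}^2)=-m^2+O_\prec(\Psi^2).
\]
To see this, replace $G_{ii}G_{jj}$ by $m^2+O_\prec(\Psi)$ in the part containing $\zeta_{ij}$, and use both bounds of Assumption~\ref{as:cond}(2). This term cancels $m^2$.

If $r=1$ and the derivative falls on $P$ or $\bar P$, the coefficient of the other factors is at most
\[
\frac{C|P'(m)|}{N^3}\sum_{i,j}|G_{ij}||(G^2)_{ij}|\le\frac{C|P'(m)|}{N^3\eta}\|G\|_F^2\prec\frac{\Gamma\Xi}{(N\eta)^2}\le\mathcal E^2 .
\]

Now let $r\ge2$. The term is an average over $i\ne j$ with prefactor $O(N^{-(r-1)/2})$. Suppose first that all derivatives fall on $G_{ij}$. For $r\ge3$ the coefficient is $O_\prec(N^{-1})$. For $r=2$ it is $O_\prec(N^{-1/2}\Psi)$, because each monomial of $\partial_{ij}^2G_{ij}$ contains an off-diagonal entry.

Suppose finally that $n\ge1$ of the factors $P,\bar P$ are differentiated. For $l\ge1$, each monomial of $\partial_{ij}^lm$ contains an entry of $G^2/N$, which is $O_\prec(\Psi^2)$ by \eqref{eq:ids}. Hence $\partial_{ij}^lP\prec\Gamma\Psi^2+\Psi^4\prec\Gamma\Psi^2$. The coefficient is then $O_\prec(N^{-1/2}(\Gamma\Psi^2)^n)$, which is $O_\prec(\mathcal E^{n+1})$.

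This proves \eqref{eq:rec}. The last claim follows from Young's and Markov's inequalities.
\end{proof}

The roots of $P$ are $m_0$ and $1/m_0$, and $\im(1/m_0)<0$. Put
\[
g=|m_0-1/m_0|=|(z-\omega_N)^2-4|^{1/2},\qquad\Lambda=\min\{|m-m_0|,|m-1/m_0|\},\qquad\vartheta=\frac1{\sqrt N}+\frac1{N\eta}.
\]
From $P(m)=(m-m_0)(m-1/m_0)$ we obtain
\begin{equation}\label{eq:stab}
\Lambda(\Lambda+g)\le3|P(m)|,\qquad|P'(m)|\le g+2\Lambda,\qquad\im m\le\im m_0+\Lambda .
\end{equation}
We also have $c\eta\le\im m_0\le g$ on $\mathcal D$.

\begin{proposition}\label{prop:flowlaw}
Uniformly in $t\in[0,T]$ and $z\in\mathcal D$, we have $\Lambda\prec\vartheta+(t/N)^{1/4}$.
\end{proposition}

\begin{proof}
Suppose that $\Lambda\prec\Lambda_0$ with $\vartheta\le\Lambda_0\le1$. This holds for $\Lambda_0=1$. By \eqref{eq:stab}, Lemma~\ref{lem:rec} applies with $\Xi=\im m_0+\Lambda_0$ and $\Gamma=g+\Lambda_0$. It gives
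\[
\Lambda(\Lambda+g)\prec(g+\Lambda_0)\vartheta+\sqrt{t/N}.
\]
Hence $\Lambda\prec\sqrt{\Lambda_0\vartheta}+(t/N)^{1/4}$. The claim follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $t=0$, and work on the event that $\Lambda\le N^\epsilon\vartheta$ throughout $\mathcal D$. Fix $E$. As $\eta$ decreases, $g$ decreases and $\vartheta$ increases. At $\eta=20$ the root nearest to $m$ is $m_0$. By continuity, this remains so as long as $N^\epsilon\vartheta<g/2$. For smaller $\eta$ we have $|m-m_0|\le\Lambda+g\le3N^\epsilon\vartheta$. This proves the first bound in \eqref{eq:local}. The second follows from \eqref{eq:entry} with $\Xi=\im m_0+\vartheta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:norm}}

We need an elementary bound. Let $B$ be a symmetric matrix with first row $(b_0,w^T)$ and complementary minor $B'$, and suppose that $b_0>\lambda_1(B')$. Then
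\begin{equation}\label{eq:block}
0\le\lambda_j(B')-\lambda_{j+1}(B)\le\frac{\|w\|^2}{b_0-\lambda_1(B')}.
\end{equation}
The first inequality is interlacing. For the second, let $\lambda\le\lambda_1(B')$. By the Schur complement formula, $B$ has exactly one more eigenvalue in $[\lambda,\infty)$ than $B'-ww^T/(b_0-\lambda)$.

Apply \eqref{eq:block} to $H$ in an orthonormal basis that begins with $\ee$. By \eqref{eq:norms} and Assumption~\ref{as:cond}(3), $\|\Pi X\Pi\|\le K+1$ with high probability. Hence $\lambda_2(H),\dots,\lambda_N(H)$ lie in $[-K-2,K+2]$ with high probability, while $\lambda_1(H)=f+O_\prec(1)$.

Take $t=0$, $K_0=K+3$, $\eta=N^{-2/3}$ and a small $\epsilon>0$. Let $|E|\le K_0$ be at distance $\varkappa\ge N^{-2/3+\epsilon}$ from $[L_-,L_+]$. Then
\[
g\sim\sqrt\varkappa\ge N^{-1/3+\epsilon/2},\qquad\im m_0\le C\eta/\sqrt\varkappa\le CN^{-1/3-\epsilon/2}.
\]
By Proposition~\ref{prop:flowlaw} and \eqref{eq:stab}, Lemma~\ref{lem:rec} applies with $\Xi=N^{-1/3}$ and $\Gamma=g$. Therefore
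\[
\Lambda\prec\frac{\mathcal E}g=\frac{N^{-2/3}}g+\frac{N^{-1/2}}{\sqrt g}+N^{-1/2}\le CN^{-1/3-\epsilon/4}.
\]
So $\im m<(N\eta)^{-1}$ for all such $E$ with high probability. This is impossible if $E$ is an eigenvalue, which proves the first claim.

The second claim follows from $|\mathbf u_j(i)|^2\le\eta\im G_{ii}(\lambda_j+\ii\eta)$ with $\eta=N^{-1+\tau}$, since $\tau$ is arbitrary. \qed

\section{Proof of Tracy--Widom limit and bulk universality}\label{sec:TW}

We begin with a Green function comparison result. It covers two cases:
\begin{align*}
&\text{(edge)}&&E=L_\pm,&&\ell=N^{-2/3},&&\psi=N^{-3/10},&&c_0=\mp1;\\
&\text{(bulk)}&&E\in(-2,2),&&\ell=N^{-1},&&\psi=1,&&c_0=0.
\end{align*}
Fix smooth functions $\chi_1,\dots,\chi_k$ with compactly supported derivatives. Fix also a smooth bounded function $\mathcal F$ on $\mathbb R^k$ with bounded derivatives of all orders. Put
\[
\theta_j(x)=\chi_j\Big(\frac{x-E}\ell\Big),\qquad\Phi(H)=\mathcal F\big(\Tr\theta_1(H),\dots,\Tr\theta_k(H)\big).
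\]

\begin{proposition}\label{prop:comp}
For $t\le T$ we have $\E\Phi(H_t)-\E\Phi(H)\prec t\sqrt N\psi$.
\end{proposition}

\begin{proof}
We first show that, simultaneously for $|x-E|\le C\ell$ and $0<|\eta|\le\ell$,
\begin{equation}\label{eq:small}
\max_{i,j}|G_{ij}(x+\ii\eta)-c_0\delta_{ij}|\prec\psi\ell/|\eta| .
\end{equation}
Let $\eta=\ell$. At the edge, both roots of $P$ equal $c_0+O(N^{-1/3})$, and $(T/N)^{1/4}\le\psi$. So the bound follows from Proposition~\ref{prop:flowlaw} and \eqref{eq:entry} with $\Xi=\psi$. In the bulk it follows from Lemma~\ref{lem:apriori} and monotonicity, since $\tau$ is arbitrary. For smaller $\eta$, integrate
\[
|\partial_\eta G_{ij}|\le\frac{\max_k\im G_{kk}(x+\ii\eta)}{\eta}\le\frac{\ell}{\eta^2}\max_k\im G_{kk}(x+\ii\ell).
\]
The bound at $\eta=\ell$, and hence \eqref{eq:small}, is stable under a change of one entry by $O_\prec(N^{-1/2})$.

Let $\theta$ be one of the $\theta_j$. The Helffer--Sj\"ostrand formula gives $\theta'(H_t)=\int G(z)\,\nu(dz)$. Here $\nu$ is a complex measure on the domain of \eqref{eq:small}, with total mass zero and $\int|\im z|^{-n}d|\nu|\le C_n\ell^{-n}$ for every $n$. Any derivative of $G_{ij}$ in the matrix entries is a polynomial in the entries of $G$. By \eqref{eq:small}, it equals a constant plus $O_\prec(\psi(\ell/|\eta|)^n)$ for some $n$, and the constant integrates to zero. Since $\partial_{ij}\Tr\theta(H_t)=(2-\delta_{ij})\theta'(H_t)_{ij}$, we obtain
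\begin{equation}\label{eq:dPhi}
\partial_{ij}^r\Phi(H_t)\prec\psi\qquad(r\ge1).
\end{equation}
This holds also after the modification of one entry. Deterministically, each of these derivatives is bounded by a power of $N$. So the remainders in Lemma~\ref{lem:cum} are again negligible.

We have $\frac d{dt}H_t=-\frac a2H+\frac{a^2}{2b}W$ for $t>0$. Integrate by parts in $W$, and apply Lemma~\ref{lem:cum} conditionally to each $X_{ij}$. The leading second order terms cancel, and up to a negligible remainder
\begin{align*}
\frac d{dt}\E\Phi(H_t)={}&-\frac a2\sum_{j=1}^k\E\Big[(\partial_j\mathcal F)\Tr\big((M+f\ee\ee^T)\theta_j'(H_t)\big)\Big]-\frac{a^2}{2N}\sum_{i<j}\E[\zeta_{ij}\partial_{ij}^2\Phi]\\
&+\frac{a^2}N\sum_i\E[\partial_{ii}^2\Phi]-\sum_{r=2}^L\frac{a^{r+1}}{2\,r!}\sum_{i<j}\E\big[\hat\kappa_{ij}^{(r+1)}\partial_{ij}^{r+1}\Phi\big].
\end{align*}
Here $\hat\kappa^{(r)}_{ij}=O(N^{-r/2})$ are the conditional cumulants of $X_{ij}$. By \eqref{eq:dPhi}, the last three sums are $O_\prec(\sqrt N\psi)$.

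For the first sum, \eqref{eq:small} shows that the support of $\theta'$ contains $O_\prec(N\ell\psi)$ eigenvalues. Hence $\Tr|\theta'(H_t)|\prec N\psi$. Let $\Pi_0$ be the spectral projection of $H_t$ onto $[-3,3]$. From $af\ee=(H_t-\wH)\ee$ we get $\|\Pi_0\ee\|\prec N^{-1/2}$. Together with \eqref{eq:norms}, this gives
\[
\big|\Tr\big((M+f\ee\ee^T)\theta'(H_t)\big)\big|\le\|\Pi M\Pi\|\Tr|\theta'(H_t)|+\frac C\ell\big(\|M\|\|\Pi_0\ee\|+f\|\Pi_0\ee\|^2\big)\prec\sqrt N\psi+\frac1{\sqrt N\ell}.
\]
In both cases $(\sqrt N\ell)^{-1}\le\sqrt N\psi$. Integration in $t$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:HT}
The conclusion of Theorem~\ref{thm:TW} on the two vectors holds with $H_T$ in place of $H$.
\end{proposition}

\begin{proof}
Write $H_T=a(H+\sqrt{s_0}W)$ with $s_0=e^T-1$, and condition on $H$. By orthogonal invariance of $W$, we may take $H$ diagonal. Let $n=N-1$, $s=s_0n/N\sim N^{-3/10}$ and $V=\operatorname{diag}(\lambda_2(H),\dots,\lambda_N(H))$. The minor of $H+\sqrt{s_0}W$ that omits $\lambda_1(H)$ is $V+\sqrt sW_n$. Since $\lambda_1(H)\sim\sqrt N$, \eqref{eq:block} gives
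\begin{equation}\label{eq:minor}
\lambda_{j+1}(H+\sqrt{s_0}W)=\lambda_j(V+\sqrt sW_n)+O_\prec(N^{-4/5}).
\end{equation}
Moreover $m_V=m+O_\prec(N^{-1})$ on $\mathcal D$, where $m$ now refers to $H$. We treat the upper edge of $V$. The lower edge is the upper edge of $-V$ and is handled in the same way.

\emph{Regularity.} Let $L=L_+$ and $\eta_*=n^{-13/20}$. By Theorem~\ref{thm:norm}, $\|V\|\le3$ and $\lambda_1(V)\le L+\eta_*$ with high probability. For $\eta\ge\eta_*$ we have $\vartheta\le N^{-c}\sqrt\eta$, so Theorem~\ref{thm:local} gives the first relation in \eqref{eq:reg}. For $\lambda\le L+\eta_*$, $x\ge0$ and $\eta\ge\eta_*$,
\[
(\lambda-L-x)^2+\eta^2\sim(\lambda-L)^2+(x+\eta)^2 .
\]
Hence
\[
\im m_V(L+x+\ii\eta)\sim\frac\eta{x+\eta}\im m_V(L+\ii(x+\eta))\sim\frac\eta{\sqrt{x+\eta}},
\]
which is the second relation. As $s^2\sim N^{-3/5}$, Proposition~\ref{prop:LY} applies. It remains to compute $E_+$ and $\gamma$.

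\emph{The edge and the scale.} The equation $sm_0'(x)=1$ is solved by
\[
x_0=\omega_N+\frac{2+s}{\sqrt{1+s}}=L+\frac{s^2}4+O(s^3).
\]
At this point
\[
x_0-sm_0(x_0)=2\sqrt{1+s}+\omega_N,\qquad-\tfrac12s^3m_0''(x_0)=(1+s)^{3/2}.
\]
Let $r_0=s^2/8$. With high probability, $R=m_V-m_0$ is analytic near the disc $|z-x_0|\le r_0$. On the boundary circle, $R\prec(N|\im z|)^{-1}$. For $|\im z|\ge N^{-1+\tau}$ this is Theorem~\ref{thm:local}. For smaller $|\im z|$ it follows from $R\prec1$, since $\tau$ is arbitrary. The bound $R\prec1$ holds by Lemma~\ref{lem:apriori}, because $|\lambda-z|\sim|\lambda-x_0-\ii s^2|$ for every eigenvalue $\lambda$ of $V$.

On the circle we have $|(z-x_0)^2-r_0^2|=2r_0|\im z|$. The maximum principle applied to $((z-x_0)^2-r_0^2)R(z)$ therefore gives
\[
R\prec(Ns^2)^{-1}\sim sN^{-1/10}\qquad\text{for }|z-x_0|\le r_0/2 .
\]
By Cauchy's estimates, $R^{(j)}\prec s^{1-2j}N^{-1/10}$ for $|z-x_0|\le r_0/4$ and $j=1,2$. On the real points of this disc, $-m_0''\sim s^{-3}$ and $|m_0'''|\le Cs^{-5}$. It follows that $\xi-x_0\prec s^2N^{-1/10}$ and $\gamma-1\prec N^{-1/10}$.

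The number $E_+$ is the minimum of the convex function $x-sm_V(x)$ on $(\lambda_1(V),\infty)$. Likewise $x_0$ minimizes $x-sm_0(x)$. The two functions differ by $O_\prec(N^{-7/10})$ on the disc, so
\[
E_+=2\sqrt{1+s}+\omega_N+O_\prec(N^{-7/10}).
\]
Since $a=(1+s_0)^{-1/2}$, we conclude that $aE_+=L_++O_\prec(N^{-7/10})$. As $7/10>2/3$, the claim follows from Proposition~\ref{prop:LY} and \eqref{eq:minor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TW}]
Fix $y_1,\dots,y_k\in\mathbb R$ and $\delta>0$. Let $\chi_j$ increase from $0$ on $(-\infty,y_j]$ to $1$ on $[y_j+\delta,\infty)$. Let $\mathcal F(u)=\prod_j(1-\chi(u_j-j))$, where $\chi$ is smooth and increases from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$. With $E=L_+$ and $\ell=N^{-2/3}$, every symmetric matrix satisfies
\[
\mathbf 1\big(\lambda_{j+1}\le L_++y_j\ell\text{ for all }j\le k\big)\le\Phi\le\mathbf 1\big(\lambda_{j+1}\le L_++(y_j+\delta)\ell\text{ for all }j\le k\big).
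\]
By Proposition~\ref{prop:comp}, $\E\Phi(H_T)-\E\Phi(H)\prec N^{-1/10}$. Now apply Proposition~\ref{prop:HT} and let $\delta\to0$, using the continuity of the limiting distribution function. At the lower edge, count the eigenvalues below the thresholds instead.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
Let $t=N^{-3/5}$ and $s=e^t-1$, so that $H_t=a(H+\sqrt sW)$. By Theorem~\ref{thm:local}, Proposition~\ref{prop:LSY} applies with high probability to $V=H$ at the energy $E/a$.

By Biane's formula \cite{Bi}, there is $u$ with $|u-E/a|\le\sqrt s$ such that
\[
\pi s\rho_s(E/a)=\inf\Big\{v>0:\ \frac{\im m(u+\ii v)}{v}\le\frac1s\Big\}.
\]
The ratio on the right is decreasing in $v$. Hence Theorem~\ref{thm:local} gives $\rho_s(E/a)=\rho_{\mathrm{sc}}(E)+o(1)$ with high probability. The $\mathrm{Sine}_1$ process is determined by its correlation functions, so the theorem holds for $H_t$.

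Finally, apply Proposition~\ref{prop:comp} in the bulk case with $k=1$, $\mathcal F(u)=e^{\ii u}$ and any smooth compactly supported $\chi_1$. The characteristic functionals of the point processes of $H$ and $H_t$ differ by $O_\prec(N^{-1/10})$. This proves the theorem.
\end{proof}

Sections~\ref{sec:local} and~\ref{sec:TW} used only Assumption~\ref{as:cond}, so Theorem~\ref{thm:general} is proved as well.

\end{document}
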